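\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[a4paper]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\one{\mathbf 1}
\def\E{\mathcal E}

\begin{document}
\title[An endpoint averaging lemma]{An endpoint averaging lemma, Carleson's theorem and the Boltzmann equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the endpoint case of the duality principle for velocity averaging. If a density is bounded and its transport derivative is a finite measure, then its velocity averages belong to $\dot B^{1/2}_{2,\infty}$, and the third index cannot be lowered. The proof combines the energy method with a stopping time in phase space and an induction on the amplitude of the density.
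\par
This lemma has two consequences. First, for hard spheres and cutoff hard potentials, the velocity averages of bounded renormalizations of DiPerna--Lions solutions of the Boltzmann equation belong to $H^{1/2}_{\rm loc}$, which answers a question of Ars\'enio and Lerner. Second, partial Fourier integrals satisfy a jump inequality at the critical exponent $2$. This inequality contains Carleson's theorem, of which we thus obtain a short kinetic proof.
\end{abstract}

\maketitle

\section{Introduction}

In kinetic theory, a gas is described by the density $f(t,x,v)\geq 0$ of its particles at time $t$, position $x$ and velocity $v$. The central model is the Boltzmann equation
\begin{equation}\label{boltzmann}
(\partial_t+v\cdot\nabla_x)f=Q(f,f).
\end{equation}
Its global solutions for large data, constructed by DiPerna and Lions \cite{dl89}, are renormalized: they satisfy
\begin{equation}\label{renormalized}
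(\partial_t+v\cdot\nabla_x)\beta(f)=\beta'(f)Q(f,f)
\end{equation}
for suitable nonlinearities $\beta$. The regularity known for these solutions comes from velocity averaging for the transport equation $(\partial_t+v\cdot\nabla_x)f=g$, or for its stationary version $v\cdot\nabla_xf=g$. It was shown in \cite{glps88} that, if $f$ and $g$ lie in $L^2$ and have bounded velocity support, then
\[
\tilde f=\int f\,dv
\]
belongs to $H^{1/2}$. We refer to \cite{dlm91,am19} for other Lebesgue spaces and for the search for settings in which half a derivative is gained.

Ars\'enio and Lerner \cite{al21} and Jabin, Lin and Tadmor \cite{jlt22} discovered that duality can replace the Hilbertian structure. Their energy method, also called the commutator method, gives
\begin{equation}\label{duality}
\|\tilde f\|_{\dot H^{1/2}}^2\leq C\|f\|_{L^p}\|v\cdot\nabla_xf\|_{L^{p'}},\qquad 1<p<\infty.
\end{equation}
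In \eqref{renormalized}, however, the density is bounded and the source is integrable. This is the excluded case $p=\infty$, and the following questions were raised in \cite{al21}:
\begin{center}
\medskip
\begin{minipage}{0.9\textwidth}
What remains of \eqref{duality} at the endpoint? Do the velocity averages of $\beta(f)$ belong to $H^{1/2}_{\rm loc}$ when $f$ is a renormalized solution of \eqref{boltzmann}?
\end{minipage}
\medskip
\end{center}
The best available answer to both is the gain of every $s<\frac12$ derivatives \cite[Corollary 1]{jlt22}. The authors of \cite{al21} also asked for definitive links between velocity averaging and the hard problems of harmonic analysis. It turns out that the endpoint provides such a link.

\medskip
In Section \ref{section:endpoint}, we prove that
\begin{equation}\label{endpoint}
\sup_{h\neq0}\frac{\|\tilde f(\cdot+h)-\tilde f\|_{L^2}^2}{|h|}\leq C\|f\|_{L^\infty}\|v\cdot\nabla_xf\|_{\mathcal M}
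\end{equation}
in every dimension, where $\mathcal M$ is the space of finite measures (Theorem \ref{thm:endpoint}). The left-hand side is the square of the $\dot B^{1/2}_{2,\infty}$ seminorm, and it cannot be replaced by the $\dot H^{1/2}$ seminorm. A direct use of the energy method loses a logarithm here, because the Hilbert transform in $v$ is unbounded on $L^\infty$. We therefore split $f$ in two. The first part is obtained by relaxing towards $f$ at a rate adapted to the source, and the energy method applies to it without loss. The second part becomes uniformly small after a local averaging in $v$, while its source remains of comparable size. An iteration concludes.

In Section \ref{section:carleson}, we explain why the logarithm is not a technicality. The estimate behind \eqref{endpoint} implies Carleson's theorem \cite{c66} on the almost everywhere convergence of Fourier integrals, as well as the weak-type theorem of Lacey and Li \cite{ll06} on directional Hilbert transforms. It actually gives more, namely jump inequalities at the exponent $2$ (Theorem \ref{thm:carleson}). The only singular integral estimate that we use is the $L^2$ bound for truncated Hilbert transforms.

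In Section \ref{section:majorants}, we deduce from \eqref{endpoint} a criterion for the full $H^{1/2}$ regularity. It requires the source to be dominated by a logarithmically convergent series of regular functions.

Finally, in Section \ref{section:boltzmann}, we verify this criterion for the Boltzmann equation. We obtain in Theorem \ref{thm:boltzmann} that
\[
\int_{\R^3}\beta(f)\varphi(v)\,dv\in H^{1/2}_{\rm loc}
\]
in the variables $(t,x)$, for DiPerna--Lions solutions with hard spheres or cutoff hard potentials, for all $\varphi\in L^\infty_c$, and for all $\beta$ with $|\beta'(z)|\leq C(1+z)^{-3/2}$. The verification rests on a new a priori estimate, which improves the integrability of $Q^\pm(f,f)/(1+f)$ by one logarithm. It follows from the entropy dissipation and from Serre's compensated integrability \cite{s18}.

\section{The energy method at the endpoint}\label{section:endpoint}

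The whole difficulty is already present for the time-dependent equation in one space dimension. Until Proposition \ref{prop:core}, we thus take $(x,v)\in\R^2$ and $T=\partial_t+v\partial_x$. The characteristics are the lines $t\mapsto(t,y+tv,v)$, and sets of characteristics are measured by $dy\,dv$. We denote by $\Pi_\lambda$ the Fourier projection in $x$ onto $\{\lambda\leq|\xi|\leq2\lambda\}$.

Let $\mathcal C$ be the class of bounded real functions $u$ on $\{t<1\}$ which vanish for $t<0$ and for which $Tu$ is a finite measure. Such functions satisfy $\|u(t)\|_{L^1}\leq\|Tu\|_{\mathcal M}$. All time integrals are taken over $(0,1)$, and we set
\[
\E(u)=\|\Pi_1\tilde u\|_{L^2_{t,x}}^2.
\]

Fix an even function $\chi\geq0$ in $C_c^\infty(-\frac14,\frac14)$ with integral one, so that $\widehat\chi\geq\frac12$ on $[-2,2]$. Let $k_0=\chi'*\chi'$ and $k=k_0'$. These kernels are supported in $(-\frac12,\frac12)$, $k$ is odd, and the Fourier transform of $k'$ is $\xi^4\widehat\chi^2$. The symbol $*$ denotes convolution in $x$. For $r\geq1$, define
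\[
\Psi_r[u](t,x,v)=\int_{|v-v'|>r}\frac{(k*u)(t,x,v')}{v-v'}\,dv'.
\]
The first lemma is the energy method of \cite{al21,jlt22}, written in physical space like the interaction identity of \cite{gp13}.

\begin{lem}\label{lem:energy}
Let $u\in\mathcal C$ be such that $|u|\leq1$, $g=Tu\in L^1$ and $\|g\|_{L^1}\leq m$. Then
\[
\E(u)\leq Cm+C\Big|\int g\,\Psi_1[u]\Big|\leq Cm\log(2+m).
\]
\end{lem}

\begin{proof}
The quadratic form $I(t)=\iint u\,\Psi_1[u]\,dx\,dv$ has a bounded symmetric kernel. Differentiating along pairs of characteristics, we find
\[
I'(t)=2\iint g\,\Psi_1[u]\,dx\,dv+\int_{|v-v'|>1}k'(x-x')\,u(t,x,v)\,u(t,x',v')\,dx\,dv\,dx'dv'.
\]
We have $\|u(t)\|_{L^2}^2\leq m$. Hence $|I(1)|\leq Cm$, by the $L^2$ bound for truncated Hilbert transforms, and removing the restriction $|v-v'|>1$ changes the last integral by at most $Cm$. The unrestricted integral is $\langle k'*\tilde u,\tilde u\rangle\geq\frac14\|\Pi_1\tilde u(t)\|_{L^2}^2$. Since $I(0)=0$, the first inequality follows. For the second one, the bounds $|k*u|\leq C$ and $\int|k*u|\,dv\leq Cm$ give $|\Psi_1[u]|\leq C\log(2+m)$.
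\end{proof}

The next lemma is the heart of this work. The selection of tiles according to their density goes back to \cite{c66,f73,lt00}, and their geometry is that of \cite{ll06}. In those works, one goes on to organize the tiles into trees and to prove that the trees are almost orthogonal. Here, Lemma \ref{lem:energy} replaces both steps.

\begin{lem}\label{lem:decomposition}
Let $u$ and $m$ be as in Lemma \ref{lem:energy}, and let $0<\epsilon<\frac12$. There exist $u^\flat,u^\sharp\in\mathcal C$ such that $\chi*(\tilde u-\tilde u^\flat)=\tilde u^\sharp$ and
\[
\E(u^\flat)\leq C_\epsilon m,\qquad |u^\sharp|\leq C_0\epsilon,\qquad \|Tu^\sharp\|_{\mathcal M}\leq C_0m,
\]
where $C_0$ is an absolute constant.
\end{lem}

\begin{proof}
In this proof, $C$ does not depend on $\epsilon$.

\emph{We begin by selecting tiles.} A tile of scale $r\in\{2,4,8,\dots\}$ is a set
\[
P=\big\{t_P\leq t<t_P+\tfrac1r,\quad l_P\leq x-c_Pt<l_P+1,\quad v\in\omega_P\big\},\qquad \omega_P=[c_P,c_P+r),
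\]
with $rt_P\in\{0,\dots,r-1\}$, $l_P\in\mathbb Z$ and $c_P\in r\mathbb Z$. We write $r_P=r$. The tiles of a given scale partition $[0,1)\times\R^2$. We shall use the enlargements
\[
R_P^N=\big\{(t,x):|t-t_P|<N/r_P,\ |x-c_Pt-l_P|<N\big\},\qquad P^*=R_P^6\times\{|v-c_P|<2r_P\}.
\]
Note that $|R_P^N|=4N^2/r_P$, and that the characteristics meeting $P^*$ form a set of measure at most $Cr_P$.

We proceed by decreasing scales. Let $g_r$ be the restriction of $g$ to the complement of the selected tiles of scale larger than $r$. A tile $P$ of scale $r$ is selected if $\int_P|g_r|\geq\epsilon r$. No tile is selected when $\epsilon r>m$, which starts the procedure. The selected tiles use disjoint portions of $g$, so that they form a finite family $\mathcal P$ with
\begin{equation}\label{packing}
M:=\sum_{P\in\mathcal P}r_P\leq\frac m\epsilon.
\end{equation}
Moreover, whether $P$ is selected or not,
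\begin{equation}\label{sparse}
\int_P|g_r|<2\epsilon r\qquad\text{for every tile $P$ of scale $2r$, with $r\geq1$.}
\end{equation}

\emph{Next, we define the two functions.} Let $\delta(t,x,v)$ be the largest $r_P$ such that $P\in\mathcal P$ and $(t,x,v)\in R_P^5\times\omega_P$, with $\delta=0$ if there is none. Then $\int\delta\leq CM$. Set $A=\log(1/\epsilon)$ and solve
\[
Tu^\flat=A\delta\,(u-u^\flat),\qquad u^\flat|_{t=0}=0.
\]
The maximum principle gives $|u^\flat|\leq1$. The difference $w=u-u^\flat$ solves $Tw+A\delta w=g$, whence $T|w|+A\delta|w|\leq|g|$. With $g^\flat=Tu^\flat=A\delta w$, it follows that
\begin{equation}\label{w:bounds}
|w|\leq2,\qquad\|w(t)\|_{L^1}\leq m,\qquad\|g^\flat\|_{L^1}\leq m,\qquad\|Tw\|_{L^1}\leq2m.
\end{equation}

For fixed $(t,x)$, consider the dyadic intervals of length one together with the intervals $\omega_P$ such that $P\in\mathcal P$ and $(t,x)\in R_P^3$. The maximal ones form a partition $\mathcal F(t,x)$ of $\R$. We define
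\[
u^\sharp(t,x,v)=w_\omega(t,x):=\frac1{|\omega|}\int_\omega(\chi*w)(t,x,v')\,dv'\qquad\text{for }v\in\omega\in\mathcal F(t,x).
\]
Clearly, $\tilde u^\sharp=\chi*\tilde w$.

\emph{We now show that $u^\sharp$ is small.} We claim that
\begin{equation}\label{small}
\int_\omega\int_{|h|\leq1}|w(t,x+h,v)|\,dh\,dv\leq C\epsilon|\omega|\qquad\text{for all }\omega\in\mathcal F(t,x).
\end{equation}
Let $r=|\omega|$, $v\in\omega$ and $|h|\leq1$, and follow the characteristic through $(t,x+h,v)$. Let $s$ be the largest time in $[0,t]$ such that $\int_s^t\delta\geq1$ along this line, with $s=0$ if there is none. By the equation for $w$,
\begin{equation}\label{forget}
|w(t,x+h,v)|\leq2e^{-A}+\int_s^t|g|=2\epsilon+\int_s^t|g|.
\end{equation}

First, $t-s\leq1/r$. This is obvious if $r=1$. Otherwise, $\omega=\omega_P$ with $(t,x)\in R_P^3$. The line then stays in $R_P^5\times\omega_P$ during $[t-1/r,t]$, so that $\delta\geq r$ there.

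Second, during $(s,t]$ the line meets no tile $P'\in\mathcal P$ of scale $r'>r$. Indeed, suppose that it does at time $s'$. It then stays in $R_{P'}^2\times\omega_{P'}$ during $[s',s'+1/r']$, where $\delta\geq r'$. Since $\int_{s'}^t\delta<1$, we have $t<s'+1/r'$. Therefore $(t,x+h)\in R_{P'}^2$, and $(t,x)\in R_{P'}^3$. As $v\in\omega_{P'}$, this contradicts the maximality of $\omega$.

The last integral in \eqref{forget} is thus at most the integral of $|g_r|$ along the line over the times in $[t-1/r,t]$. As $h$ and $v$ vary, these segments sweep a region covered by a bounded number of tiles of scale $2r$. Hence \eqref{small} follows from \eqref{sparse}. In particular, $|u^\sharp|\leq C\epsilon$.

\emph{We estimate the source of $u^\sharp$.} On a given characteristic, $u^\sharp$ coincides piecewise with one of the functions $w_\omega$. The interval $\omega$ changes only when the line enters or leaves one of the convex sets $R_P^3\times\omega_P$. The jumps of $u^\sharp$ therefore have total mass at most $C\epsilon M\leq Cm$. Between the jumps, we use
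\[
(\partial_t+v\partial_x)w_\omega=\frac1{|\omega|}\int_\omega\big(\chi*Tw+(v-v')\,\chi'*w\big)(t,x,v')\,dv'.
\]
The absolutely continuous part of $Tu^\sharp$ thus has mass at most
\[
\|Tw\|_{L^1}+\iint\sum_{\omega\in\mathcal F(t,x)}|\omega|\int_\omega|\chi'*w|\,dv\,dx\,dt.
\]
The intervals of length one contribute at most $Cm$, by \eqref{w:bounds}. By \eqref{small}, the others contribute at most $\sum_{P\in\mathcal P}C\epsilon r_P^2|R_P^3|\leq C\epsilon M\leq Cm$. We conclude that $\|Tu^\sharp\|_{\mathcal M}\leq Cm$.

\emph{It remains to apply the energy method to $u^\flat$.} Write $\Psi_r=\Psi_r[u^\flat]$. By Lemma \ref{lem:energy}, it suffices to bound $\int g^\flat\Psi_1$. Define
\[
\Phi_r=\int_{|v-v'|>r}\frac{(k_0*u^\flat)(t,x,v')}{(v-v')^2}\,dv',\qquad
\Theta_r=\int_{|v-v'|>r}\frac{(k_0*g^\flat)(t,x,v')}{(v-v')^2}\,dv'.
\]
Then $|\Phi_r|\leq C/r$ and $T\Phi_r=\Psi_r+\Theta_r$. At a point where $\delta>0$, let $\Lambda$ be the largest $r_P$ such that $P\in\mathcal P$ and $P^*$ contains the point. Note that $\Lambda\geq\delta$. Substituting $r=\Lambda$ after the differentiation, we have
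\begin{equation}\label{three}
\int g^\flat\Psi_1=\int g^\flat(\Psi_1-\Psi_\Lambda)+\int g^\flat\,(T\Phi_r)|_{r=\Lambda}-\int g^\flat\Theta_\Lambda.
\end{equation}

The function $\Psi_1-\Psi_r$ is the convolution in $v$ of the bounded function $k*u^\flat$ with $v^{-1}\one_{\{1<|v|\leq r\}}$. This operator has range $r$ and is bounded on $L^2$, uniformly in $r$. Thus, for fixed $(t,x)$, the integral of $|\Psi_1-\Psi_r|$ over an interval of length $4r$ is at most $Cr$. Since $|g^\flat|\leq2A\Lambda$, the first term of \eqref{three} is bounded by
\[
2A\sum_{P\in\mathcal P}r_P\int_{P^*}|\Psi_1-\Psi_{r_P}|\leq CAM.
\]

For the second term, consider a characteristic meeting exactly $\nu$ of the sets $P^*$. Its part in $\{\delta>0\}$ consists of at most $5\nu$ intervals on which $\delta$ and $\Lambda$ are constant. We integrate $A\delta w\,T\Phi_\Lambda$ by parts on each of them. As $|\delta\Phi_\Lambda|\leq C$, the result is at most $CA(\nu+\int|Tw|\,dt)$. After integration over all characteristics, the second term is bounded by $CA(M+m)$.

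For the third term, write $\delta=\delta(t,x,v)$ and $\delta'=\delta(t,x',v')$. This term is bounded by
\[
CA^2\int\frac{\delta\,\delta'}{(v-v')^2}\,\one_{\{|x-x'|\leq\frac12\}}\one_{\{|v-v'|>\Lambda(t,x,v)\}}\,dt\,dx\,dv\,dx'dv'.
\]
Where the integrand does not vanish, we have $|v-v'|\geq\delta$, and also $|v-v'|\geq\delta'$. Indeed, otherwise $(t,x',v')\in R_P^5\times\omega_P$ for some $P\in\mathcal P$ with $r_P>|v-v'|$. This gives $(t,x,v)\in P^*$ and $\Lambda\geq r_P>|v-v'|$, which is impossible. Using $\delta\delta'\leq\delta^2+\delta'^2$ and symmetry, we bound the integral by
\[
C\int\delta^2\int_{|v-v'|\geq\delta}\frac{dv'}{(v-v')^2}\,dt\,dx\,dv\leq C\int\delta\leq CM.
\]
In view of \eqref{packing}, these three estimates yield $\E(u^\flat)\leq C_\epsilon m$, which completes the proof.
\end{proof}

The function $u^\sharp$ solves a problem of the same type as $u$, with a smaller amplitude. This allows us to remove the logarithm.

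\begin{prop}\label{prop:core}
Let $\tau>0$, and let $u$ be a bounded function on $\{t<\tau\}$ which vanishes for $t<0$ and for which $Tu$ is a finite measure. Then, for all $\lambda>0$,
\[
\lambda\|\Pi_\lambda\tilde u\|_{L^2((0,\tau)\times\R)}^2\leq C\|u\|_{L^\infty}\|Tu\|_{\mathcal M},
\]
where $C$ is an absolute constant.
\end{prop}

\begin{proof}
We may assume that $u$ is real. Replacing it by $u(\tau t,x/\lambda,v/(\lambda\tau))$, we may also assume that $\tau=\lambda=1$. For $m>0$, let
\[
\phi(m)=\sup\big\{(\E(u)/m)^{1/2}:u\in\mathcal C,\ |u|\leq1,\ \|Tu\|_{\mathcal M}\leq m\big\}.
\]
Convolution in $(t,x)$ with a mollifier supported in $\{t>0\}$ preserves these constraints and makes $Tu$ integrable. Since $\E$ is lower semicontinuous, the supremum is unchanged if we require $Tu\in L^1$. Lemma \ref{lem:energy} therefore gives $\phi(m)^2\leq C\log(2+m)$.

In Lemma \ref{lem:decomposition}, we have $\E(u)^{1/2}\leq\E(u^\flat)^{1/2}+2\E(u^\sharp)^{1/2}$, because $\widehat\chi\geq\frac12$ on $[-2,2]$. The function $u^\sharp/(C_0\epsilon)$ is bounded by one, and its source has mass at most $m/\epsilon$. Hence
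\[
\phi(m)\leq C_\epsilon^{1/2}+2C_0\epsilon^{1/2}\phi(m/\epsilon).
\]
We fix $\epsilon$ with $2C_0\epsilon^{1/2}\leq\frac12$ and iterate. By the logarithmic bound, $2^{-j}\phi(m/\epsilon^j)\to0$, and so $\phi(m)\leq2C_\epsilon^{1/2}$.
\end{proof}

We pass to higher dimensions one coordinate at a time, as in \cite{al21}. From now on, we write $x=(x_1,x')$ and $v=(v_1,v')$, the projection $\Pi_\lambda$ acts in $x_1$, and $\bar f(x,v')=\int f\,dv_1$.

\begin{thm}\label{thm:endpoint}
Let $f\in L^1\cap L^\infty(\R^n_x\times\R^n_v)$ be compactly supported in $v$ and such that $v\cdot\nabla_xf$ is a finite measure. Then $\tilde f$ belongs to $\dot B^{1/2}_{2,\infty}(\R^n)$.

More precisely, if $f$ vanishes for $|v|>R$, then, for all $h\in\R^n$,
\[
\|\tilde f(\cdot+h)-\tilde f\|_{L^2}^2\leq C_nR^{n-1}|h|\,\|f\|_{L^\infty}\|v\cdot\nabla_xf\|_{\mathcal M}.
\]
\end{thm}

\begin{proof}
After a mollification in $x$, we may assume that $g=v\cdot\nabla_xf\in L^1$. For almost every $(y',v')$, we apply Proposition \ref{prop:core} to
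\[
u(t,x_1,v_1)=\one_{\{t>0\}}f(x_1,y'+tv',v_1,v').
\]
Its source is the sum of its trace at $t=0$ and of $\one_{\{t>0\}}g(x_1,y'+tv',v_1,v')$. Integrating in $(y',v')$, we obtain
\[
\tau\lambda\|\Pi_\lambda\bar f\|_{L^2_{x,v'}}^2\leq C\|f\|_{L^\infty}\big(\|f\|_{L^1}+\tau\|g\|_{L^1}\big).
\]
Letting $\tau\to\infty$ gives
\begin{equation}\label{slice}
\lambda\|\Pi_\lambda\bar f\|_{L^2_{x,v'}}^2\leq C\|f\|_{L^\infty}\|v\cdot\nabla_xf\|_{\mathcal M}.
\end{equation}
By the Cauchy--Schwarz inequality in $v'$, the same bound holds for $\lambda\|\Pi_\lambda\tilde f\|_{L^2}^2$, with an additional factor $C_nR^{n-1}$. The sum of $\lambda^{-1}\min(1,\lambda^2h_1^2)$ over dyadic $\lambda$ is at most $C|h_1|$. This proves the estimate for translations in $x_1$, and the other coordinates are treated in the same way.
\end{proof}

\begin{rema}
The theorem is optimal. Take $f=\phi(x)\varphi(v)$, where $\phi$ is the indicator function of a cube and $\int\varphi=1$. Then $\|\tilde f(\cdot+h)-\tilde f\|_{L^2}^2$ is comparable to $|h|$ for small $h$, so that $\tilde f\notin\dot B^{1/2}_{2,q}$ for $q<\infty$. Mollifying $\phi$ shows that \eqref{duality} fails for $p=\infty$, even among smooth functions.
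\end{rema}

\begin{rema}
The time-dependent case follows by a standard lifting. Fix $\theta\geq0$ in $C_c^\infty(1,2)$ with $\int\theta(v_0)v_0^n\,dv_0=1$. Given $f(t,x,v)$, the function
\begin{equation}\label{lifting}
\theta(v_0)f(t,x,v/v_0)
\end{equation}
solves a stationary equation in dimension $n+1$, with position $(t,x)$ and velocity $(v_0,v)$, and its average is $\tilde f$. Thus, if $f\in L^1\cap L^\infty$ vanishes for $|v|>R$, with $R\geq1$, then
\begin{equation}\label{endpoint:time}
\|\tilde f(\cdot+h)-\tilde f\|_{L^2(\R^{1+n})}^2\leq C_nR^n|h|\,\|f\|_{L^\infty}\|(\partial_t+v\cdot\nabla_x)f\|_{\mathcal M},\qquad h\in\R^{1+n}.
\end{equation}
\end{rema}

\section{Averaging lemmas and Carleson's theorem}\label{section:carleson}

We now read Proposition \ref{prop:core} by duality. Given numbers $a_I$ indexed by the bounded intervals $I\subset\R$, and $\alpha>0$, let $N_\alpha(a_I)$ be the supremum of the cardinalities of all families of disjoint intervals with $|a_I|>\alpha$. We refer to \cite{jsw08} for the role of such jump counting functions in harmonic analysis.

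\begin{thm}\label{thm:carleson}
Let $F(t,x)\in L^2(\R^2)$ be such that $\Pi_1F=F$. Then, for all $\alpha>0$,
\begin{equation}\label{jump:1}
\alpha^2\iint_{\R^2}N_\alpha\Big(\int_IF(t,y+tv)\,dt\Big)dy\,dv\leq C\|F\|_{L^2}^2.
\end{equation}
Moreover, for all $G\in L^2(\R)$ and $\alpha>0$,
\begin{equation}\label{jump:2}
\alpha^2\int_\R N_\alpha\Big(\int_I\widehat G(\xi)e^{i\xi v}\,d\xi\Big)dv\leq C\|G\|_{L^2}^2.
\end{equation}
\end{thm}

\begin{proof}
The integrals over $I$ depend continuously on the endpoints of $I$. By monotone convergence, we may therefore restrict these endpoints to a finite subset of some interval $[-\tau,\tau]$, and $(y,v)$ to a bounded set. Let $N(y,v)$ be the resulting counting function in \eqref{jump:1}, and choose measurably an extremal family of intervals $I_j(y,v)$. Define
\[
u(t,y+tv,v)=\sum_{j\leq N(y,v)}\epsilon_j(y,v)\one_{I_j(y,v)}(t),
\]
where the unimodular factors $\epsilon_j$ make $\epsilon_j\int_{I_j}F(t,y+tv)\,dt$ positive. Then $|u|\leq1$ and $\|Tu\|_{\mathcal M}\leq2\iint N$. By Proposition \ref{prop:core}, translated in time,
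\[
\alpha\iint N\leq\iint\tilde uF\,dt\,dx\leq\|\Pi_1\tilde u\|_{L^2}\|F\|_{L^2}\leq C\Big(\iint N\Big)^{1/2}\|F\|_{L^2}.
\]
This proves \eqref{jump:1}.

For \eqref{jump:2}, we again restrict $I$ to $[-\tau,\tau]$ and $v$ to a bounded set. Take a real Schwartz function $\phi$ with compactly supported Fourier transform and $\phi\geq1$ on $[-1,1]$. For large $L$, the estimate \eqref{jump:1} applies to
\[
F(t,x)=\one_{\{|t|\leq\tau\}}\widehat G(t)e^{3ix/2}\phi(x/L),
\]
and $\|F\|_{L^2}^2\leq CL\|G\|_{L^2}^2$. Uniformly in $I$, $v$ and $|y|\leq L$, we have
\[
\Big|\int_IF(t,y+tv)\,dt\Big|=\phi(y/L)\Big|\int_I\widehat G(t)e^{3itv/2}\,dt\Big|+O(1/L).
\]
We apply \eqref{jump:1} with $\alpha/2$, keep only $|y|\leq L$, and divide by $L$.
\end{proof}

\begin{rema}
Retaining only the set where $N_\alpha\geq1$ in \eqref{jump:2}, we find that Carleson's maximal operator is of weak type $(2,2)$. This is the theorem of \cite{c66}. In the variables $(y,v)$, restricting the integral in \eqref{jump:1} to $I$ amounts to a Fourier projection onto the sector $\{\eta/\xi\in I\}$. The same observation thus recovers the weak-type bound of \cite{ll06} for directional Hilbert transforms on one frequency band.

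Bounds for the $r$-variation of partial Fourier integrals were proved in \cite{osttw12} for $r>2$, and they fail for $r=2$. The inequality \eqref{jump:2} is the substitute for $r=2$. We have found neither \eqref{jump:1} nor \eqref{jump:2} in the literature.
\end{rema}

\section{Sources with regular majorants}\label{section:majorants}

We have seen that an integrable source does not suffice for the $H^{1/2}$ regularity. The next result gives a sufficient condition which is adapted to collision operators. No regularity is required of the source itself, and its majorants need only be small where $f$ differs from a Lipschitz function. We write $X\lesssim Y$ when $X\leq CY$ for a constant $C$ depending only on fixed data.

\begin{thm}\label{thm:criterion}
Let $f(x,v)$ be bounded and compactly supported, and let $v\cdot\nabla_xf=\sum_{j\geq1}g_j$. Suppose that there are constants $0<s<1$ and $C_1\geq1$, functions $G_j\geq|g_j|$ supported in a fixed compact set, and functions $a_j$ with $|a_j|+|\nabla_xa_j|\leq C_1$, such that
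\begin{equation}\label{hyp:1}
\|G_j\|_{L^1}\leq2^{C_1j},\qquad\|G_j(\cdot+z)-G_j\|_{L^1}\leq2^{C_1j}|z|^s\quad\text{for all }z\in\R^{2n},
\end{equation}
and
\begin{equation}\label{hyp:2}
\sum_{j\geq1}\Big(j\|g_j\|_{L^1}+\iint G_j|f-a_j|^2\,dx\,dv\Big)<\infty.
\end{equation}
Then $\tilde f$ belongs to $H^{1/2}(\R^n)$.
\end{thm}

\begin{proof}
We may assume that $f$ is real, that $|f|\leq1$, and that no $G_j$ vanishes identically. Let $g=v\cdot\nabla_xf$. As in Theorem \ref{thm:endpoint}, it suffices to prove that $\lambda\|\Pi_\lambda\bar f\|_{L^2}^2$ is summable over $\lambda=2,4,8,\dots$

\emph{We first remove the irregular part of the source.} Fix $\lambda$, set $h=\lambda^{-1/(4n+6)}$, and let $J$ be the largest integer with $2^{C_1J}\leq h^{-s/2}$. By \eqref{hyp:2}, the numbers
\[
m_\lambda=h^{s/2}+\sum_{j>J}\|g_j\|_{L^1}
\]
are summable over dyadic $\lambda$. Let $G_j^h$ be the convolution of $G_j$ with the probability density $ch^{-2n}e^{-|z|/h}$ on $\R^{2n}$, and define
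\[
W=1+\sum_{j\leq J}G_j^h,\qquad g^\flat=\sum_{j\leq J}\frac{g_j}{G_j}G_j^h,
\]
with $0/0=0$. By \eqref{hyp:1},
\begin{equation}\label{weights}
\sum_{j\leq J}\|G_j\|_{L^1}\lesssim h^{-s/2},\qquad\sum_{j\leq J}\|G_j^h-G_j\|_{L^1}\lesssim h^{s/2},\qquad W\lesssim h^{-2n-1}.
\end{equation}
Hence $|g^\flat|\leq W$ and $\|g-g^\flat\|_{L^1}\lesssim m_\lambda$. Furthermore, $\log G_j^h$ and $\log W$ are Lipschitz with constant $1/h$.

Let $\mathcal R=(W+v\cdot\nabla_x)^{-1}$ be given by integration along characteristics. This operator is positive, $\mathcal RW=1$, and $\|W\mathcal R\phi\|_{L^1}\leq\|\phi\|_{L^1}$. We set
\[
f^\sharp=\mathcal R(g-g^\flat),\qquad f^\flat=f-f^\sharp=\mathcal R(g^\flat+Wf).
\]
Both functions have their velocity support in a fixed compact set, and
\begin{equation}\label{sharp}
|f^\flat|\leq2,\qquad|f^\sharp|\leq3,\qquad\|Wf^\sharp\|_{L^1}+\|v\cdot\nabla_xf^\sharp\|_{L^1}\lesssim m_\lambda.
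\end{equation}
The endpoint estimate \eqref{slice} therefore gives $\lambda\|\Pi_\lambda\bar f^\sharp\|_{L^2}^2\lesssim m_\lambda$. No loss could be afforded in this step.

\emph{We apply the energy method to $f^\flat$.} Its source $S=g^\flat+Wf^\sharp$ satisfies $\|S\|_{L^1}\lesssim1$ and $|S|\leq4W$. For $i=1,2$, let $P_i$ be the convolution in $x_1$ with $\lambda\chi^{(i)}(\lambda x_1)$. Let $H$ be the convolution in $v_1$ with the principal value of $1/v_1$. The operator $HP_1P_2$ is self-adjoint, and $[v\cdot\nabla_x,HP_1P_2]\phi=\lambda P_2^2\bar\phi$. The energy identity of \cite{al21} thus reads
\begin{equation}\label{energy:2}
\lambda\|P_2\bar f^\flat\|_{L^2}^2=2\big|\langle P_1S,HP_2f^\flat\rangle\big|,
\end{equation}
and its left-hand side controls $\lambda\|\Pi_\lambda\bar f^\flat\|_{L^2}^2$. We split $H=H_0+H_\infty$, where $H_0$ has its kernel restricted to $|v_1|\leq h$.

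For fixed $v_1$, the function $H_\infty f^\flat$ is an average of $f^\flat$ in its first velocity variable, with a weight bounded by $1/h$. Summing \eqref{slice} over dyadic frequencies, we get $\|H_\infty P_2f^\flat\|_{L^2_{x,v'}}\lesssim h^{-1}\lambda^{-1/2}$. Since $\|S\|_{L^2}\lesssim h^{-n-1/2}$, the contribution of $H_\infty$ to \eqref{energy:2} is $O(\lambda^{-1/4})$, hence $O(m_\lambda)$.

The weight $W$ is comparable to a constant on intervals of length $3h$, so that $H_0$ is bounded on $L^2(W)$. The contribution of $H_0$ is therefore at most a constant times
\[
\iint W^{-1}|P_1S|^2+\iint W|P_2f^\flat|^2.
\]
If $G$ is $W$ or one of the $G_j^h$, the Lipschitz bound on $\log G$ gives
\begin{equation}\label{commutator}
\big\|G^{\pm1/2}P_i(G^{\mp1/2}\phi)-P_i\phi\big\|_{L^2}\lesssim(\lambda h)^{-1}\|\phi\|_{L^2}.
\end{equation}
By \eqref{sharp} and \eqref{commutator}, the terms $Wf^\sharp$ in $S$ and $f^\sharp$ in $f^\flat$ contribute $O(\iint W|f^\sharp|^2)=O(m_\lambda)$. Using also the Cauchy--Schwarz inequality in $j$, we arrive at
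\begin{equation}\label{almost}
\lambda\|\Pi_\lambda\bar f\|_{L^2}^2\lesssim m_\lambda+\|P_2f\|_{L^2}^2+\sum_{j\leq J}\iint\Big(\frac{|P_1(g_jG_j^h/G_j)|^2}{G_j^h}+G_j^h|P_2f|^2\Big).
\end{equation}

\emph{Finally, we sum over the frequencies.} The functions
\[
\phi_j=g_j/\sqrt{G_j},\qquad\psi_j=\sqrt{G_j}\,(f-a_j)
\]
do not depend on $\lambda$, and $\sum_j(\|\phi_j\|_{L^2}^2+\|\psi_j\|_{L^2}^2)<\infty$ by \eqref{hyp:2}. The functions $(G_j^h)^{1/2}g_j/G_j$ and $(G_j^h)^{1/2}(f-a_j)$ differ from them by $O(|G_j^h-G_j|^{1/2})$ pointwise. Moreover, $|P_2a_j|\lesssim\lambda^{-1}$. It then follows from \eqref{weights} and \eqref{commutator} that the last sum in \eqref{almost} is at most a constant times
\[
h^{s/2}+(\lambda h)^{-2}h^{-s/2}+\sum_{j\geq1}\big(\|P_1\phi_j\|_{L^2}^2+\|P_2\psi_j\|_{L^2}^2\big).
\]
The first two terms are $O(m_\lambda)$. Since $\chi'$ and $\chi''$ have mean zero, Plancherel's theorem gives $\sum_\lambda\|P_i\phi\|_{L^2}^2\lesssim\|\phi\|_{L^2}^2$. Hence \eqref{almost} is summable, and the proof is complete.
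\end{proof}

\begin{rema}
The hypotheses are preserved by the lifting \eqref{lifting}. Indeed, \eqref{hyp:1} is a bound in $B^s_{1,\infty}$, and this space is stable under smooth cutoffs and changes of variables on compact sets. Theorem \ref{thm:criterion} thus holds for the operator $\partial_t+v\cdot\nabla_x$, with $x$ replaced by $(t,x)$ in the hypotheses and in the conclusion.
\end{rema}

\section{The Boltzmann equation}\label{section:boltzmann}

We take $n=3$ and $T=\partial_t+v\cdot\nabla_x$. The collision operator is $Q(f,f)=Q^+(f,f)-fL(f)$, where
\[
Q^+(f,f)=\iint_{\R^3\times\mathbb S^2}Bf'f'_*\,dv_*d\sigma,\qquad L(f)=\iint_{\R^3\times\mathbb S^2}Bf_*\,dv_*d\sigma.
\]
As usual, $f_*$, $f'$ and $f'_*$ are the values of $f$ at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma.
\]
We assume that
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma b(\cos\theta),\qquad\cos\theta=\frac{v-v_*}{|v-v_*|}\cdot\sigma,\qquad0\leq\gamma\leq1,
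\end{equation}
where $b\geq0$ is bounded and has a positive integral. Hard spheres correspond to $\gamma=1$ and $b$ constant.

To a function $f(v)\geq0$, we associate the quantities
\begin{gather*}
e=\int(1+|v|^2)f\,dv,\qquad\mathcal S=\Big(\det\int(1,v)\otimes(1,v)f\,dv\Big)^{1/3},\\
\mathcal D=\iiint B\,(f'f'_*-ff_*)\log\frac{f'f'_*}{ff_*}\,dv\,dv_*d\sigma.
\end{gather*}
Let $B_R$ be the ball of radius $R\geq1$ in $\R^3$ centered at the origin. Distinguishing whether $f'f'_*\leq2ff_*$ or not yields the classical bound
\begin{equation}\label{classical}
\int_{B_R}\frac{Q^+(f,f)+fL(f)}{1+f}\,dv\leq C(R^4e+\mathcal D).
\end{equation}
Our aim is to improve it by a logarithm. We shall use that, for each fixed $v_*$ and all measurable $E\subset\R^3$,
\begin{equation}\label{spreading}
\big|\{(v,\sigma)\in B_V\times\mathbb S^2:v'\in E\text{ or }v'_*\in E\}\big|\leq CV^{3/2}|E|^{1/2}.
\end{equation}
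Indeed, the set where $1+\cos\theta<\eta$ has measure at most $CV^3\eta$. Outside this set and for fixed $\sigma$, the map $v\mapsto v'$ is injective, with Jacobian $(1+\cos\theta)/8$. The pairs with $v'\in E$ thus have measure at most $CV^3\eta+C|E|/\eta$, and we optimize in $\eta$. Changing $\sigma$ into $-\sigma$ handles $v'_*$.

The first lemma concerns a gas which is dense on a substantial set of velocities. Such a gas either dissipates much entropy or has a large moment determinant.

\begin{lem}\label{lem:dense}
Let $V\geq2$ and $a\geq1$. Suppose that $f\geq a$ on a set $E\subset B_V$ with $|E|\geq1/V$. Then
\[
a^{1/3}\int_{B_V}f\,dv\leq CV^C(\mathcal D+\mathcal S),
\]
where $C$ only depends on the kernel.
\end{lem}

\begin{proof}
Let $\rho=\int_{B_V}f$, so that $\rho\geq a/V$. The set $E_*=\{v_*\in B_V:f_*\geq\rho/(2|B_V|)\}$ carries at least half of this mass. For $v_*\in E_*$, define
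\[
Z(v_*)=\{(v,\sigma)\in E\times\mathbb S^2:f'f'_*\geq ff_*/2\}.
\]
For the measure $B\,dv\,d\sigma$, the set $E\times\mathbb S^2$ has mass at least $c|E|^{1+\gamma/3}\geq cV^{-2}$.

Suppose first that, for every $v_*\in E_*$, the complement of $Z(v_*)$ carries at least half of this mass. Then $\mathcal D\geq cV^{-2}a\rho$. Otherwise, since $B\leq CV$, we have $|Z(v_*)|\geq cV^{-3}$ for some $v_*\in E_*$. On this set, $v'$ and $v'_*$ lie in $B_{2V}$ and
\[
\max(f',f'_*)\geq a_1:=cV^{-3/2}(a\rho)^{1/2}.
\]
By \eqref{spreading}, we deduce that $f\geq a_1$ on a subset of $B_{2V}$ of measure at least $cV^{-9}$.

This alternative does not use that $a\geq1$. In its second case, we may thus apply it once more, with $a_1$ in place of $a$ and $CV^9$ in place of $V$. Note that $a_1\geq cV^{-2}a$. We conclude that either $\mathcal D\geq cV^{-C}a\rho$, which suffices, or
\[
f\geq a_2:=cV^{-C}a^{1/4}\rho^{3/4}
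\]
on a set $E_2\subset B_{V_2}$ with $|E_2|\geq1/V_2$, where $V_2=CV^C$.

For a unit vector $(\tau,\xi)\in\R^4$, the set $\{v\in B_{V_2}:|\tau+\xi\cdot v|<\eta\}$ has measure at most $CV_2^3\eta$. Hence $\int_{E_2}(\tau+\xi\cdot v)^2dv\geq cV^{-C}$. All four eigenvalues of the moment matrix are therefore at least $cV^{-C}a_2$, and
\[
\mathcal S\geq cV^{-C}a_2^{4/3}\geq cV^{-C}a^{1/3}\rho.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:log}
Let $\mu(v)=\max(2,|v|,f(v))$. For every $R\geq1$, one has
\[
\int_{B_R}\iint\frac B{1+f}\Big(f'f'_*\log\max(\mu',\mu'_*)+ff_*\log\mu_*\Big)dv_*d\sigma\,dv\leq C_R(e+\mathcal D+\mathcal S).
\]
\end{lem}

\begin{proof}
We cut the first term into the pieces $N\leq\max(\mu',\mu'_*)<2N$, and the second one into the pieces $N\leq\mu_*<2N$, where $N$ is dyadic. Set $V=N^\kappa$, with $\kappa>0$ small. Any bounded range of $N$ is handled by \eqref{classical}. We may thus assume that $V\geq\max(R,4)$ and $2V<N$.

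Consider first the collisions for which the ratio $f'f'_*/(ff_*)$ lies outside $[V^{-1/2},V^{1/2}]$. There, both integrands are bounded by $C/\kappa$ times the integrand of $\mathcal D$. For each of the two terms, the pieces are disjoint, and so their total contribution is $O(\mathcal D)$.

For the other collisions, both integrands are at most
\[
CV^{1/2}(\log N)\,B\frac f{1+f}f_*.
\]
Since $\gamma\leq1$, the region where $|v_*|>V$ or $f<1/V$ contributes at most $C_RV^{-1/2}(\log N)\,e$, which is summable in $N$.

In the remaining region, all four velocities lie in $B_{2V}$. For the first term, we then have $\max(f',f'_*)\geq N$. For the second one, we have $f_*\geq N$, whence $f'f'_*\geq NV^{-3/2}\geq N^{2/3}$. In both cases, $v'$ or $v'_*$ belongs to
\[
E=\{v\in B_{2V}:f(v)\geq N^{1/3}\}.
\]
By \eqref{spreading}, this region contributes at most
\[
CV^3(\log N)\,|E|^{1/2}\int_{B_V}f\,dv.
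\]
If $|E|\leq V^{-8}$, this is at most $CV^{-1}(\log N)\,e$. Otherwise, Lemma \ref{lem:dense} applies with $V^8$ in place of $V$, and gives the bound $CV^CN^{-1/9}(\log N)(\mathcal D+\mathcal S)$. Both bounds are summable in $N$ if $\kappa$ is small enough.
\end{proof}

We now specify the class of solutions. Let $\Omega\subset\R_t\times\R^3_x$ be open. We say that $f\geq0$ is a \emph{DiPerna--Lions solution} in $\Omega$ if:
\begin{itemize}
\item the functions $e$ and $\mathcal D$ are locally integrable in $\Omega$;
\item \eqref{renormalized} holds in distributions for all $\beta\in C^1([0,\infty))$ with $(1+z)\beta'(z)$ bounded;
\item there is a locally finite measure $\mathfrak m$, with values in the non-negative symmetric matrices, such that
\begin{equation}\label{conservation}
\partial_t\int f\,dv+\nabla_x\cdot\int vf\,dv=0,\qquad\partial_t\int vf\,dv+\nabla_x\cdot\Big(\int v\otimes vf\,dv+\mathfrak m\Big)=0.
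\end{equation}
\end{itemize}
The global solutions of \cite{dl89}, which exist for all data with finite mass, energy, entropy and second spatial moment, have these properties. The bound on $\mathcal D$ is proved in \cite{dl91}, and the form \eqref{conservation} of the momentum balance in \cite{lm01}.

We use two further known results. The first one is Serre's inequality \cite{s18}: a smooth, compactly supported field $\mathbb A$ of non-negative symmetric matrices on $\R^4$ satisfies
\begin{equation}\label{serre}
\int_{\R^4}(\det\mathbb A)^{1/3}\leq C\|\operatorname{Div}\mathbb A\|_{L^1}^{4/3}.
\end{equation}
The second one is the regularity of the gain term, discovered by Lions \cite{l94}. We need it in the form given by Bouchut and Desvillettes \cite{bd98}: under \eqref{kernel},
\begin{equation}\label{gain}
\|\nabla_vQ^+(F,F)\|_{L^2_v}\leq C\|(1+|v|)^2F\|_{L^2_v}^2.
\end{equation}

\begin{thm}\label{thm:boltzmann}
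Assume \eqref{kernel}, and let $f$ be a DiPerna--Lions solution of \eqref{boltzmann} in $\Omega$. Let $\beta\in C^1([0,\infty))$ satisfy $|\beta'(z)|\leq C(1+z)^{-3/2}$. Then, for every $\varphi\in L^\infty_c(\R^3)$,
\[
\int_{\R^3}\beta(f)\varphi(v)\,dv\in H^{1/2}_{\rm loc}(\Omega).
\]
\end{thm}

\begin{proof}
\emph{We first check that $\mathcal S$ is locally integrable.} This application of \eqref{serre} is due to Serre \cite{s18}. Add $\mathfrak m$ to the spatial block of $\int(1,v)\otimes(1,v)f\,dv$. By \eqref{conservation}, the resulting matrix is non-negative and divergence free. We multiply it by a non-negative cutoff, mollify, and apply \eqref{serre}. The monotonicity of the determinant and Fatou's lemma give $\mathcal S\in L^1_{\rm loc}(\Omega)$.

\emph{Next, we decompose the source.} Let $\vartheta$ be smooth and non-increasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set $f_0=0$ and, for $j\geq1$,
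\[
f_j=f\,\vartheta(2^{-j}f)\,\vartheta(2^{-j}|v|),\qquad Q_j=Q^+(f_j,f_j)-Q^+(f_{j-1},f_{j-1}),\qquad L_j=L(f_j-f_{j-1}).
\]
The functions $Q_j$ and $L_j$ are non-negative, with sums $Q^+(f,f)$ and $L(f)$. Since $f_j\neq f_{j-1}$ only where $\mu\geq2^{j-1}$, Lemma \ref{lem:log} yields
\begin{equation}\label{key}
\sum_{j\geq1}j\,\frac{Q_j+fL_j}{1+f}\in L^1_{\rm loc}(\Omega\times\R^3).
\end{equation}

Let $\zeta\in C_c^\infty(\Omega)$ and $u=\zeta\varphi\beta(f)$. Choose $\psi\geq0$ in $C_c^\infty(\Omega\times\R^3)$ with $\psi\geq1$ on the support of $\zeta\varphi$. We apply the time-dependent form of Theorem \ref{thm:criterion} to $u$. The pieces of the source, their majorants and the associated Lipschitz functions are given by the triples
\begin{gather*}
\big(\varphi\beta(f)T\zeta,\ C\psi,\ 0\big),\qquad\big(\zeta\varphi\beta'(f)Q_j,\ C\psi Q_j,\ \zeta\varphi\beta(\infty)\big),\\
\big(-\zeta\varphi f\beta'(f)L_j,\ C\psi L_j,\ \zeta\varphi\beta(0)\big),
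\end{gather*}
listed in the order of increasing $j$. The assumption on $\beta$ gives
\[
|\beta'(f)|+|\beta(f)-\beta(\infty)|^2\lesssim\frac1{1+f},\qquad f|\beta'(f)|+|\beta(f)-\beta(0)|^2\lesssim\frac f{1+f}.
\]
Therefore, \eqref{hyp:2} follows from \eqref{key}.

\emph{There remains to verify \eqref{hyp:1}.} Let $N=2^j$ and $F=\zeta_1f_j$, where $\zeta_1\in C_c^\infty(\Omega)$ takes values in $[0,1]$ and equals $1$ on the support of $\psi$. Then $0\leq F\leq2N$, and $F$ vanishes for $|v|>2N$. By \eqref{renormalized} and \eqref{classical}, we also have $\|TF\|_{L^1}\lesssim N^5$. Applying \eqref{endpoint:time} to $F\phi$, we obtain
\begin{equation}\label{averages}
\Big\|\int\big(F(\cdot+z,v)-F(\cdot,v)\big)\phi(v)\,dv\Big\|_{L^2(\R^4)}\lesssim N^C\|\phi\|_{L^\infty}|z|^{1/2}
\end{equation}
for all $z\in\R^4$ and all bounded $\phi$.

On the support of $\psi$, the functions $L(F)$, $\nabla_vL(F)$ and $Q^+(F,F)$ are $O(N^C)$. The increments of $L(F)$ in $(t,x)$ are controlled by \eqref{averages}, and those of $Q^+(F,F)$ in $v$ by \eqref{gain}.

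For the increments of $Q^+(F,F)$ in $(t,x)$, we mollify it in $v$ at a scale $\eta\leq1$. By \eqref{gain}, the error is $O(N^C\eta)$ in $L^2_v$. By the weak form of the gain term, the mollified function is
\[
\iint F(t,x,w)F(t,x,w_*)\,\Xi_v(w,w_*)\,dw\,dw_*,
\]
where $|\Xi_v|\lesssim N\eta^{-3}$ on $B_{2N}\times B_{2N}$. We translate one factor at a time and apply \eqref{averages}, with the velocity of the other factor fixed. The increment is then $O(N^C\eta^{-3}|z|^{1/2})$ in $L^2(\R^4)$, uniformly in $v$. For $|z|\leq1$, we choose $\eta=|z|^{1/8}$. This proves \eqref{hyp:1} with $s=\frac18$, larger translations being trivial.

Theorem \ref{thm:criterion} now shows that $\tilde u\in H^{1/2}(\R^4)$, which concludes the proof.
\end{proof}

\begin{rema}
Since $Q_j$ and $L_j$ are locally $O(2^{Cj})$, the estimate \eqref{key} implies that $Q^+(f,f)/(1+f)$ and $fL(f)/(1+f)$ belong locally to $L\log L$. We do not know whether a source in $L\log L$ is enough, for a general bounded density, to place the averages in $H^{1/2}$. Our proof also uses the regularity of the majorants $Q_j$ and $L_j$.
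\end{rema}

The angular cutoff is used throughout this last section. Without it, the source in \eqref{renormalized} contains derivatives in $v$ whose coefficients are merely integrable in $(t,x)$. The optimal regularity of the averages in that case, and for the Landau equation, is not addressed by the present arguments.

\end{document}
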